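\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title{On weak approximation for random cubic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over any number field and in every dimension at least three, almost all cubic hypersurfaces satisfy weak approximation when they are ordered by the size of their coefficients. This is the statistical form of a prediction of Colliot-Th\'el\`ene. The theorem of Browning, Le Boudec and Sawin gives one rational point on almost every locally soluble such hypersurface over $\QQ$. We show that the rational points are dense in the adelic points, with no place excluded.

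The proof starts by counting the forms which vanish at one or two given points, using the determinant of a lattice. This gives approximation to any fixed precision. We then use secants and tangents to pass from finitely many rational points to a dense set. The main step is the construction of one map from affine space which is surjective on local points at all large primes, including the primes of nodal reduction.
\end{abstract}

\keywords{Weak approximation, cubic hypersurface, determinant of a lattice, secant and tangent process}
\subjclass[2020]{14G12, 11P21, 11D25, 11H06}
\maketitle

\section{Introduction}

\subsection{Setup of the problem}
Fix a number field $K$ of degree $D$, with ring of integers $\oo$, and an integer $n\ge 4$. Put $N=\binom{n+3}{3}$. For a ring $R$, let $\cF(R)\cong R^N$ be the module of cubic forms in $x_0,\dots,x_n$ with coefficients in $R$. A form $f$ defines a hypersurface $V_f\subset\PP^n$, and we call $f$ \emph{smooth} if $V_f$ is smooth.

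For an archimedean place $v$, let $\|\cdot\|_v$ be the standard Hermitian norm on $K_v^m$, and put $\|z\|=\max_{v\mid\infty}\|z\|_v$. The number of $f\in\cF(\oo)$ with $\|f\|\le A$ has order $A^{ND}$.

A smooth projective variety $V$ over $K$ satisfies \emph{weak approximation} if $V(K)$ is dense in $\prod_v V(K_v)$, where the product is over all places. The condition is empty unless $V$ is everywhere locally soluble, and it includes the Hasse principle. We ask how often it holds for $V_f$.

\subsection{Statement of main result}

\begin{theorem}\label{T1}
Let $K$ be a number field and let $n\ge4$. The number of $f\in\cF(\oo)$ with $\|f\|\le A$ for which $V_f$ is singular or fails weak approximation is $o(A^{ND})$ as $A\to\infty$.
\end{theorem}

Our second result concerns an individual hypersurface. It refers to the \emph{admissible} forms of Definition \ref{adm}. These may have one node, and they include all forms outside a set of codimension two.

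\begin{theorem}\label{T2}
There is a constant $M_0=M_0(n)$ with the following property. Let $f\in\cF(\oo)$ be smooth, with $V_f(K)\ne\emptyset$. Let $S$ be a finite set of places containing the archimedean places, the places of residue characteristic at most $M_0$, and the places at which the reduction of $f$ is not admissible. Then the closure of $V_f(K)$ in $\prod_vV_f(K_v)$ is
$$\mathcal{C}_S\times\prod_{v\notin S}V_f(K_v),$$
where $\mathcal{C}_S$ is its closure in $\prod_{v\in S}V_f(K_v)$.
\end{theorem}

\begin{remark}
Theorem \ref{T1} also holds when hypersurfaces are ordered by their height in $\PP^{N-1}(K)$. A point of relative height at most $B$ has an integral representative with $\|f\|^D\lesssim B$, and the number of such points has order $B^N$ by Schanuel's theorem. A positive proportion of these hypersurfaces are everywhere locally soluble \cite{PV,BBL}. Thus a positive proportion have a nonempty dense set of rational points.
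\end{remark}

\begin{remark}
We do not settle the case $n=3$ of cubic surfaces. Section \ref{S5} needs $n\ge4$ in several places. Most seriously, it uses a line through a node defined over the residue field, and a nodal cubic surface need not have one. Discarding the surfaces with a local point that reduces to a node at a large prime leads to a squarefree sieve for the discriminant, which we do not know how to carry out.
\end{remark}

\subsection{Motivation for the problem and previously known results}

\subsubsection{Individual hypersurfaces}
Colliot-Th\'el\`ene conjectured that the Brauer--Manin obstruction controls the rational points of smooth projective rationally connected varieties \cite{CT}. For smooth cubic hypersurfaces with $n\ge4$ the obstruction is vacuous (see his appendix to \cite{PV}), so they should all satisfy weak approximation.

Skinner \cite{Sk} proved this for $n\ge16$, and Swarbrick Jones \cite{SJ} treated singular cubics of large dimension. Harari \cite{Ha} proved it for smooth cubics of dimension at least three which contain a rational line. Refinements of the circle method give the Hasse principle for smooth forms in nine variables over $\QQ$ \cite{Ho} and in ten variables over number fields \cite{BV}. These methods do not reach a general cubic threefold or fourfold.

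\subsubsection{Random hypersurfaces}
Poonen and Voloch \cite{PV} conjectured that almost all Fano hypersurfaces over $\QQ$ satisfy the Hasse principle. Browning, Le Boudec and Sawin \cite{BLS} proved this except for cubic surfaces, and Browning and Zanoli \cite{BZ} have recently settled that case. These are the closest predecessors of Theorem \ref{T1}.

Such averaging arguments detect points of height bounded in terms of the coefficients. Weak approximation imposes infinitely many conditions on each hypersurface, so it cannot be checked with those points alone. As far as we know, it had not been proved even for a positive proportion of cubic threefolds or fourfolds over $\QQ$.

\subsubsection{Secants and tangents}
The construction of new points on a cubic from old ones is classical \cite{Ma,Ko}. Swinnerton-Dyer \cite{SD} used it to describe the adelic closure of an $R$-equivalence class on a smooth cubic surface, showing that no condition appears at places of good reduction. Theorem \ref{T2} is a statement of the same kind. For us it is essential that it also covers places of nodal reduction, whose number is not bounded as $f$ varies. Related constructions have been used for weak approximation over function fields \cite{Hu,Ti,TZ}.

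\subsection{Main ideas of the proof}
In their work on the periodic Gross--Pitaevskii hierarchy, Gressman, Sohinger and Staffilani \cite{GSS} count solutions of $\langle m,x\rangle=c$ in two stages. For fixed $m$, the solutions form a coset of a lattice. Its determinant is $|m_*|$, where $m_*$ is the primitive part of $m$, and this controls the number of solutions in a ball. They then sum $1/|m_*|$ over $m$ by grouping together the vectors with a common primitive direction. The normals which carry many solutions turn out to be rare enough that nothing is lost.

We apply this scheme to the equations $f(x)=f(y)=0$, with $f$ as the unknown. Over $\QQ$, and for $x,y$ of size $X$, the lattice of solutions has determinant of order $X^4|(x\wedge y)_*|$. Lemmas \ref{count} and \ref{recip} are the two stages. They bound the second moment of the number of rational points in a prescribed open set, which leads to Proposition \ref{P1}. The use of these lattices in a second moment, the computation of their determinants, and the use of linear forms to produce short vectors go back to \cite{BLS}. We need a version with local conditions over a number field, and we prove it in full.

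The passage from fixed precision to density has two parts. Let $S$ consist of the archimedean places and the places above primes up to some $M$.

At places in $S$, two suitably placed rational points define a map from affine space whose image contains a given neighbourhood on $V_f$. By compactness, finitely many such maps suffice. The positions required of the points are stable under perturbation of $f$, so Proposition \ref{P1} supplies them.

At places outside $S$ we have no control over our rational points. We show that this does not matter. Starting from \emph{any} point, three tangent steps and two secant steps reach \emph{every} local point, provided that the reduction is admissible. Since inadmissibility has codimension two, a sieve shows that this holds at all places outside $S$ for most $f$.

\subsection{Organization of the paper}
Section \ref{S2} contains notation and the geometric tools. In Section \ref{S3} we carry out the lattice point count. Theorem \ref{T1} is proved in Section \ref{S4}, assuming Theorem \ref{T2}, whose proof is in Section \ref{S5}. Appendix A contains the dimension count needed for the sieve.

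\section{Some notation and tools from geometry}\label{S2}

\subsection{Places and measures}
We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $n$ and $K$, and $a\asymp b$ if $a\lesssim b\lesssim a$.

For $v\mid\infty$ put $d_v=[K_v:\mathbb{R}]$. For finite $v$, let $\oo_v$ be the valuation ring and $q_v$ the size of the residue field. We give a uniformizer absolute value $q_v^{-1}$, and put $\|z\|_v=\max_i|z_i|_v$ and $d_v=1$. Haar measures are chosen so that each $\oo_v$ has measure $1$ and $\oo$ has covolume $1$ in $\prod_{v\mid\infty}K_v$. Let $\Omega_v=\{f\in\cF(K_v):\|f\|_v\le1\}$.

For $z\in\oo^m$ and $B>0$, we write $z_{B,v}=z/B$ if $v\mid\infty$ and $z_{B,v}=z$ otherwise. A \emph{test function} on $K_v^m$ is nonnegative, continuous and compactly supported. For finite $v$ we also require it to be locally constant and supported in $\oo_v^m$. If $S$ is a finite set of places containing the archimedean ones, then for test functions $w_v$,
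\begin{equation}\label{equi}
\lim_{B\to\infty}B^{-mD}\sum_{z\in\oo^m}\prod_{v\in S}w_v(z_{B,v})=\prod_{v\in S}\int w_v.
\end{equation}
The zero set of a nonzero polynomial $g$ has measure zero. Hence, given $S$ and $\varepsilon>0$, there is $\kappa>0$ such that for large $A$,
\begin{equation}\label{small}
\#\{f\in\cF(\oo):\|f\|\le A,\ |g(f_{A,v})|_v<\kappa\text{ for some }v\in S\}\le\varepsilon A^{ND}.
\end{equation}

\subsection{Secants and tangents}\label{sectan}
Let $k$ be a field of characteristic other than $2$ and $3$, let $f\in\cF(k)$, and let $V=V_f$. We use the same letter for a point and a vector representing it. Put $L(x,y)=\nabla f(x)\cdot y$, so that
$$f(sx+ty)=s^3f(x)+s^2tL(x,y)+st^2L(y,x)+t^3f(y).$$
The tangent hyperplane at a smooth point $R$ is $T_R=\{L(R,\cdot)=0\}$.

If $f(x)=f(y)=0$, then $f$ also vanishes at
$$x\circ y:=L(y,x)x-L(x,y)y.$$
We call two points $x,y\in V$ \emph{transversal} if $L(x,y)L(y,x)\ne0$. This means that the line through them meets $V$ in exactly three distinct points, namely $x$, $y$ and $x\circ y$. Any two of the three are then transversal, and $\circ$ gives the remaining one. If $x$ is a smooth point, both $L(x,\cdot)$ and $L(\cdot,x)$ are nonzero forms. So if $V$ is geometrically integral, the points transversal to $x$ form a dense open subset.

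If $f(x)=0$ and $u,u'$ are any vectors, then $y=L(x,u')u-L(x,u)u'$ satisfies $L(x,y)=0$. Hence $f$ vanishes at
$$\tau(x;u,u'):=f(y)x-L(y,x)y.$$
Given $P\in V(k)$, we define polynomial maps $\Phi_j$ over $k$, from affine spaces to the cone over $V$, by $\Phi_0=P$ and
\begin{align*}
\Phi_{j+1}(\bu,u,u')&=\tau(\Phi_j(\bu);u,u')&&(j=0,1,2),\\
\Phi_{j+1}(\bu,\bu')&=\Phi_j(\bu)\circ\Phi_j(\bu')&&(j=3,4).
\end{align*}
Let $Y_j(P)\subset V(k)$ be the set of points represented by nonzero values of $\Phi_j$ at arguments in $k$. By homogeneity, it is unchanged if $f$ or the vector $P$ is rescaled. We will use two rules.
\begin{itemize}
\item[(T)] Let $j\le2$, let $R\in Y_j(P)$ be smooth, and let $Q\in V(k)$ satisfy $L(R,Q)=0\ne L(Q,R)$. Then $Q\in Y_{j+1}(P)$.
\item[(S)] Let $j\in\{3,4\}$ and let $Q_1,Q_2\in Y_j(P)$ be transversal. Then $Q_1\circ Q_2\in Y_{j+1}(P)$.
\end{itemize}
For (T), take $u=Q$ and any $u'$ with $L(R,u')=1$. Then $\tau(R;u,u')=-L(Q,R)Q$.

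\subsection{Admissible forms}
For a smooth point $R$, let $\beta_R$ be the restriction to $T_R$ of the quadratic form $L(\cdot,R)$. We use the same letter for the associated bilinear form.

\begin{definition}\label{adm}
A form $f\in\cF(k)$ is \emph{admissible} if the following hold over $\bar k$.
\begin{enumerate}
\item[(i)] The subscheme $\{\nabla f=0\}$ of $\PP^n$ is empty or is one reduced point, called the node.
\item[(ii)] At every smooth point $R$ of $V_f$ we have $\beta_R\ne0$.
\item[(iii)] The smooth points at which $\beta_R$ has rank one form a set of dimension at most $n-3$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{geom}
Let $f$ be admissible and $V=V_f$.
\begin{enumerate}
\item[(a)] $V$ and all its hyperplane sections are geometrically integral cubics. Each hyperplane section has at most $2^n$ singular points. In particular, each hyperplane is $T_R$ for at most $2^n$ points $R$.
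\item[(b)] If $R$ is smooth, then $\{Q\in V:L(R,Q)=L(Q,R)=0\}$ has dimension at most $n-3$. If also $k$ is infinite and $R\in V(k)$, then the $k$-points of $V\cap T_R$ are Zariski dense in it.
\item[(c)] Suppose that $(1,0,\dots,0)$ is the node, and write $f=x_0f_2+f_3$ with $f_2,f_3$ forms in $x_1,\dots,x_n$. Then $f_2$ has rank $n$. Moreover $W=\{f_2=f_3=0\}\subset\PP^{n-1}$ is a smooth, geometrically integral complete intersection which lies in no hyperplane.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that the section by $\{x_n=0\}$ is singular along an integral curve $E$. Then $\partial_0f,\dots,\partial_{n-1}f$ vanish on $E$, so $E\cap\{\partial_nf=0\}$ is a closed subscheme of $\{\nabla f=0\}$. It is either $E$ or has length $2\deg E\ge2$, contrary to (i). Thus the singularities are isolated, and B\'ezout's theorem bounds their number. A hypersurface of dimension at least two with isolated singularities is geometrically integral.

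(b) The nonzero quadratic form $\beta_R$ cannot vanish on the integral cubic $V\cap T_R$. This gives the first claim. By the proof of (T), applied over $\bar k$, the map $\tau(R;\cdot)$ dominates $V\cap T_R$. This gives the second.

(c) In the chart $x_0=1$, the ideal $(f_2,\partial_if_2+\partial_if_3)$ is the maximal ideal near the origin exactly when $f_2$ has rank $n$. So $\nabla f_2(y)\ne0$ for $y\in W$. If $\nabla f_3(y)=-\lambda\nabla f_2(y)$, then $(\lambda,y)$ is a second singular point of $V$. Hence $W$ is a smooth complete intersection of dimension $n-3\ge1$, and so it is geometrically connected. Its homogeneous ideal $(f_2,f_3)$ contains no nonzero linear form.
\end{proof}

Let $H=\{\ell=0\}$ be a hyperplane. A pair $(R,Q)$ with $R\in V\cap H$ and $Q\in V$ is \emph{regular for $H$} if $L(R,Q)=0\ne L(Q,R)$ and the forms $\ell$, $f$, $L(\cdot,Q)$ have linearly independent differentials at $R$.

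\begin{lemma}\label{reg}
Let $f$ be admissible, and let $R$ be a smooth point of $V\cap H$ at which $\beta_R$ has rank at least two. Then $(R,Q)$ is regular for $H$ for all $Q\in V\cap T_R$ outside one hyperplane and one quadric of $T_R$.
\end{lemma}

\begin{proof}
The differentials of $\ell$ and $f$ are independent, with common kernel $T_R\cap H$. On this kernel, the differential of $L(\cdot,Q)$ is $\xi\mapsto2\beta_R(\xi,Q)$. By the rank assumption, there is $\xi\in T_R\cap H$ with $\beta_R(\xi,\cdot)\ne0$ on $T_R$. It suffices that $\beta_R(\xi,Q)\ne0$ and $\beta_R(Q,Q)\ne0$.
\end{proof}

\subsection{Point counts and the sieve}
We use the estimates of Lang and Weil \cite{LW} in the following form. Let $Z\subset\PP^n$ be a locally closed set over $\FF_q$, defined by equations and inequations whose number and degrees are bounded in terms of $n$. If $\dim Z\le r$, then $\#Z(\FF_q)=O_n(q^r)$. If $Z$ is geometrically irreducible of dimension $r$, then $\#Z(\FF_q)=q^r+O_n(q^{r-1/2})$.

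The next lemma is proved in Appendix A.

\begin{lemma}\label{sieve}
There is a nonzero integer polynomial $g_1$ on $\cF$ which vanishes at all inadmissible forms in characteristic zero. Moreover, for every $\varepsilon>0$ there is $M$ such that, for large $A$, at most $\varepsilon A^{ND}$ forms $f\in\cF(\oo)$ with $\|f\|\le A$ have inadmissible reduction at some place of residue characteristic greater than $M$.
\end{lemma}

\section{Approximation to a fixed precision}\label{S3}

The aim of this section is the following result.

\begin{proposition}\label{P1}
Let $S_0$ be a finite set of places containing the archimedean ones. For $v\in S_0$, let $\cN_v\subset\Omega_v$ be a compact set of smooth forms, and let $\cO_v\subset\PP^n(K_v)$ be an open set which meets $V_f(K_v)$ for every $f\in\cN_v$. Then there are only $o(A^{ND})$ forms $f\in\cF(\oo)$ such that $f_{A,v}\in\cN_v$ for all $v\in S_0$, $V_f$ is everywhere locally soluble, and $V_f(K)$ does not meet $\prod_{v\in S_0}\cO_v$.
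\end{proposition}

\subsection{Rewriting the count}
Fix a large $M$, and let $S$ consist of $S_0$ and the places of residue characteristic at most $M$. Apply \eqref{small} to the discriminant with $\varepsilon=1/M$, obtaining $\kappa$.

For $v\in S_0$, the smooth forms with a point in $\cO_v$ form an open set. Choose a test function $\psi_v\le1$ which is supported in this set and in $\{\|f\|_v\le2\}$, and which equals $1$ on $\cN_v$. For $v\in S\setminus S_0$, put $\cO_v=\PP^n(K_v)$, and let $\psi_v$ be the indicator function of the compact open set
$$\{f\in\Omega_v:|\disc f|_v\ge\kappa,\ V_f(K_v)\ne\emptyset\}.$$

Next choose, for $v\in S$, a test function $\eta_v$ on $K_v^{n+1}$ supported in the cone over $\cO_v$. We require $\frac12<\|x\|_v<1$ on its support if $v\mid\infty$, and $\|x\|_v=1$ otherwise. By compactness, we can arrange that every $f$ in the support of $\psi_v$ has a zero at which $\eta_v>0$.

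Let $\theta_\epsilon$ be the indicator function of $\{|t|_v\le\epsilon\}\subset K_v$, divided by the measure of this set. For smooth $f$, define the local density
\begin{equation}\label{sigma}
\sigma_v(f)=\lim_{\epsilon\to0}\int\eta_v(x)\theta_\epsilon(f(x))\,dx.
\end{equation}
Since $\nabla f\ne0$ on the support of $\eta_v$, the implicit function theorem shows that the limit exists, uniformly on compact sets of smooth forms. The function $\sigma_v$ is continuous, locally constant if $v$ is finite, and positive on the support of $\psi_v$. So $w_{k,v}=\psi_v/\sigma_v^k$ is a test function for $k=0,1,2$.

Put
$$X=A^{3/5},\qquad \mu=(X^{n-2}/A)^D,$$
and note that $\mu\to\infty$. Call $x\in\oo^{n+1}$ \emph{primitive} if its coordinates generate the unit ideal. Call it \emph{balanced} if there are $n$ linear forms over $\oo$, independent over $K$ and of norm at most $X^{3/4}$, which vanish at $x$. Let $\cX$ be the set of primitive balanced $x$ with $X/2\le\|x\|_v\le X$ for all $v\mid\infty$. Define
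$$\eta(x)=\prod_{v\in S}\eta_v(x_{X,v}),\qquad w_k(f)=\prod_{v\in S}w_{k,v}(f_{A,v}),\qquad r(f)=\sum_{x\in\cX,\ f(x)=0}\eta(x),$$
and let $\cM_k=\sum_{f\in\cF(\oo)}w_k(f)r(f)^k$.

In the rest of this section, $O(\cdot)$ and $o(\cdot)$ may depend on all these choices, while $\lesssim$ and $C$ do not. By \eqref{equi}, $\cM_0=A^{ND}(\Theta+o(1))$, where $\Theta=\prod_{v\in S}\int\psi_v\lesssim1$. We will prove that
\begin{align}
\cM_1&=A^{ND}\mu\Big(\Theta\prod_{v\notin S}(1-q_v^{-n-1})+o(1)\Big),\label{M1}\\
\cM_2&\le A^{ND}\mu^2\big((1+C/M)\Theta+o(1)\big).\label{M2}
\end{align}

Let us check that these bounds imply Proposition \ref{P1}. Since $w_1^2=w_0w_2$, the Cauchy--Schwarz inequality gives $\cM_1^2\le\cM_2\sum_{r(f)>0}w_0(f)$. Therefore
$$\sum_{r(f)=0}w_0(f)\le(C/M+o(1))A^{ND}.$$
(If $\Theta=0$, then $w_0=0$ and this is trivial.) Every form counted in the proposition has $r(f)=0$. By the choice of $\kappa$, all but at most $A^{ND}/M$ of them have $w_0(f)=1$. As $M$ is arbitrary, the proposition follows.

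\subsection{Some number theory}
We identify $\oo$ with $\ZZ^D$ and regard $\oo$-modules as lattices over $\ZZ$. Let $e:\ZZ^a\to\ZZ^b$ be a linear map of rank $b$. Let $I$ be the index of its image, and put $J=\det(ee^T)^{1/2}$. The rows of $e$ span a lattice of determinant $J$, which has index $I$ in its saturation. A saturated lattice and its orthogonal lattice have the same determinant \cite{Mc}, so
\begin{equation}\label{det}
\det(\ker e)=J/I.
\end{equation}

\begin{lemma}\label{bal}
The number of primitive $x$ with $X/2\le\|x\|_v\le X$ for all $v\mid\infty$ which are not balanced is $\lesssim X^{(n+5/12)D}$.
\end{lemma}

\begin{proof}
The linear forms over $\oo$ vanishing at $x$ form a lattice of rank $nD$. By \eqref{det}, its determinant is $\asymp X^D$. If $x$ is not balanced, the largest $D$ successive minima exceed $X^{3/4}$. Minkowski's second theorem then gives a nonzero form $b$ with $b(x)=0$ and $\|b\|\lesssim X^{1/(4(n-1))}$. Since $n\ge4$, there are $\lesssim X^{5D/12}$ such forms. Each vanishes at $\lesssim X^{nD}$ vectors $x$.
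\end{proof}

Let $k\in\{1,2\}$, and let $\bx$ be a $k$-tuple of linearly independent vectors, written $x$ or $(x,y)$. Evaluation at these vectors is a surjective linear map $e_\bx:\cF(K_v)\to K_v^k$. The image of the measure $w_{k,v}(f)\,df$ under $e_\bx$ has a continuous density, and we let $\rho_v(\bx)$ be its value at $0$. This is a continuous function of $\bx$, locally constant if $v$ is finite. For $v\notin S$ we use the same definition, with $w_{k,v}$ the indicator function of $\Omega_v$.

For $\bx\in\cX^k$, let $\Lambda_\bx$ be the lattice of forms in $\cF(\oo)$ which vanish at $\bx$. For independent $x,y\in\cX$, let $\mathfrak{g}(x,y)$ be the ideal generated by the coordinates of $x\wedge y$, and put
$$h(x,y)=\frac{\prod_{v\mid\infty}\|x\wedge y\|_v^{d_v}}{\Nm\mathfrak{g}(x,y)}\le X^{2D}.$$
When $K=\QQ$, this is the length of the primitive part of $x\wedge y$.

\begin{lemma}\label{count}
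For independent $x,y\in\cX$ we have $\det\Lambda_x\asymp X^{3D}$ and $\det\Lambda_{x,y}\asymp X^{4D}h(x,y)$. For $v\notin S$ we have $\rho_v(x)=1$ and $\rho_v(x,y)=\|x\wedge y\|_v^{-1}$. Uniformly in $\bx$,
$$\sum_{f\in\Lambda_\bx}w_k(f)=A^{(N-k)D}\Big(X^{-3kD}\prod_v\rho_v(\bx_{X,v})+o\Big(\frac1{\det\Lambda_\bx}\Big)\Big),$$
and the first term in the parentheses is $O(1/\det\Lambda_\bx)$.
\end{lemma}

\begin{proof}
We apply \eqref{det} to $e_\bx$. The index $I$ is a product of local indices $I_v$. For $k=1$ we have $I=1$ and $J\asymp X^{3D}$.

Let $k=2$. At a finite place, choose coordinates over $\oo_v$ in which $x=(1,0,\dots,0)$ and $y=(a,b,0,\dots,0)$, where $a$ or $b$ is a unit. The nonzero $2\times2$ minors of $e_\bx$ are among $\pm a^2b,\pm ab^2,\pm b^3$. Hence $I_v=|b|_v^{-1}=\|x\wedge y\|_v^{-1}$ and $I=\Nm\mathfrak{g}(x,y)$. At an archimedean place, a unitary change of coordinates gives the same form with $x=(\|x\|_v,0,\dots,0)$. The largest minor then has size $\asymp X^5|b|\asymp X^4\|x\wedge y\|_v$. This gives the determinants.

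We next find short vectors. Let $b$ and $b'$ run over the short linear forms vanishing at $x$ and at $y$. The products of $bb'$ with the coordinate functions span $\Lambda_{x,y}$ over $K$. Indeed, in coordinates in which $x$ and $y$ are the first two basis vectors, their span contains every cubic monomial except $x_0^3$ and $x_1^3$. Similarly, the products of $b$ with quadratic monomials span $\Lambda_x$ over $K$. Multiplying by a $\ZZ$-basis of $\oo$, we see that $\Lambda=\Lambda_\bx$ is spanned over $\QQ$ by vectors of norm $\lesssim X^{3/2}=A^{9/10}$. So it has a fundamental domain of diameter $\lesssim A^{9/10}$.

The finite part of $w_k$ is periodic modulo a fixed integer $m$. The archimedean part $w_\infty=\prod_{v\mid\infty}w_{k,v}$ is uniformly continuous with compact support. Comparing the sum over each coset of $m\Lambda$ with an integral, we obtain
$$\sum_{f\in\Lambda}w_k(f)=\frac{A^{(N-k)D}}{\det\Lambda}\Big(\int_{\Lambda\otimes\mathbb{R}}w_\infty\cdot\prod_{v\nmid\infty}\int_{\Lambda_v}w_{k,v}+o(1)\Big),$$
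where $\Lambda_v=\Lambda\otimes_\oo\oo_v$ carries its probability Haar measure. The product of the integrals is $O(1)$. By linear changes of variables,
$$\int_{\Lambda\otimes\mathbb{R}}w_\infty=JX^{-3kD}\prod_{v\mid\infty}\rho_v(\bx/X),\qquad\int_{\Lambda_v}w_{k,v}=\rho_v(\bx)/I_v.$$
In particular $\rho_v=I_v$ for $v\notin S$. Substituting $\det\Lambda=J/I$ completes the proof.
\end{proof}

It remains to sum the reciprocal determinants. We group the vectors $y$ by their direction modulo $x$, following the treatment of $\sum1/|m_*|$ in \cite{GSS}.

\begin{lemma}\label{recip}
For $x\in\cX$ and $0<\delta\le1$,
$$\sum_{\substack{y\in\cX\setminus Kx\\ h(x,y)\le(\delta X^2)^D}}\frac1{h(x,y)}\lesssim(\delta^{n-2}X^{n-1})^D+X^{5D/2}.$$
\end{lemma}

\begin{proof}
Let $\pi$ be the orthogonal projection along $x$, taken at each archimedean place. Then $\Gamma=\pi(\oo^{n+1})\cong\oo^{n+1}/\oo x$ is a lattice of rank $nD$ and determinant $\asymp X^{-D}$. It is generated by vectors of norm $\lesssim1$, so
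\begin{equation}\label{gam}
\#\{m\in\Gamma:\|m\|\le R\}\lesssim X^DR^{nD}\qquad(R\ge1).
\end{equation}
If $m=\pi(z)\ne0$, one of the short forms $b$ vanishing at $x$ has $b(z)\ne0$. Then $b(m)=b(z)$ is a nonzero algebraic integer, and so $\|m\|\ge X^{-3/4}$.

Given $y$, let $\Gamma_y=K\pi(y)\cap\Gamma$. The local coordinates used in Lemma \ref{count} show that $\Gamma_y=\mathfrak{g}(x,y)^{-1}\pi(y)$. Since $\|x\wedge y\|_v=\|x\|_v\|\pi(y)\|_v$ for $v\mid\infty$, this lattice of rank $D$ has determinant $\asymp X^{-D}h(x,y)$.

Let $m$ be a shortest nonzero vector of $\Gamma_y$. Minkowski's theorem gives $\|m\|^D\lesssim\det\Gamma_y$, and the inclusion $\oo m\subset\Gamma_y$ gives the reverse bound. Thus $h(x,y)\asymp X^D\|m\|^D$.

The vector $m$ determines $\Gamma_y$. The points of $\Gamma_y$ are $\|m\|$-separated and $\|m\|\le\|\pi(y)\|\le X$, so there are $\lesssim(X/\|m\|)^D$ possibilities for $\pi(y)$. Each comes from $\lesssim1$ vectors $y\in\cX$. Hence the sum is
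$$\lesssim\sum_{m\in\Gamma,\ 0<\|m\|\lesssim\delta X}\|m\|^{-2D}.$$
By \eqref{gam}, the terms with $\|m\|\le1$ contribute $\lesssim X^DX^{3D/2}$. The terms with $R<\|m\|\le2R$ contribute $\lesssim X^DR^{(n-2)D}$ for $R\ge1$. Summing over dyadic $R$ proves the lemma.
\end{proof}

\subsection{The proof of Proposition \ref{P1}}
We have to prove \eqref{M1} and \eqref{M2}. For $v\in S$, we first note that
\begin{equation}\label{loc}
\int\eta_v(x)\rho_v(x)\,dx=\int\psi_v,\qquad\iint\eta_v(x)\eta_v(y)\rho_v(x,y)\,dx\,dy\le\int\psi_v.
\end{equation}
To see this, multiply the $k$-th power of the integral in \eqref{sigma} by $w_{k,v}(f)$ and integrate in $f$. As $\epsilon\to0$, the result tends to $\int w_{k,v}\sigma_v^k=\int\psi_v$. Now carry out the integration in $f$ first. Bounded convergence gives the first claim, and Fatou's lemma gives the second.

\medskip
\textbf{The first moment.} By Lemma \ref{count},
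$$\cM_1=A^{ND}\mu\,X^{-(n+1)D}\sum_{x\in\cX}\eta(x)\Big(\prod_{v\in S}\rho_v(x_{X,v})+o(1)\Big).$$
By Lemma \ref{bal}, we may drop the condition that $x$ is balanced. The nonzero vectors with $\|x\|\le X$ that are divisible by a prime $\mathfrak{p}$ number $\lesssim(X^D/\Nm\mathfrak{p})^{n+1}$. So we may impose primitivity only at primes of norm at most $M'$, with an error $O(1/M')$ in the normalized sum. We apply \eqref{equi} and \eqref{loc}, and let $M'\to\infty$. This gives \eqref{M1}.

\medskip
\textbf{The second moment.} Each $x\in\cX$ is proportional to $\lesssim1$ vectors $y\in\cX$, and $w_2=O(w_1)$. So the proportional pairs contribute $O(\cM_1)=o(A^{ND}\mu^2)$.

By Lemma \ref{count}, the independent pairs contribute $A^{ND}\mu^2$ times
\begin{equation}\label{pairs}
X^{-2(n+1)D}\sum_{x,y}\eta(x)\eta(y)\Big(\prod_v\rho_v(x_{X,v},y_{X,v})+o\Big(\frac{X^{2D}}{h(x,y)}\Big)\Big),
\end{equation}
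and the product over $v$ is $O(X^{2D}/h(x,y))$. Lemma \ref{recip} with $\delta=1$ shows that the error terms add up to $o(1)$. For fixed $\delta$, the same lemma shows that the pairs with $h(x,y)\le(\delta X^2)^D$ contribute
$$O(\delta^{(n-2)D}+X^{(7/2-n)D})=O(\delta)+o(1).$$

For the remaining pairs, write
$$h(x,y)/X^{2D}=\prod_v\|x_{X,v}\wedge y_{X,v}\|_v^{d_v}.$$
Every factor is at most $1$, so every norm in this product exceeds $\delta^D$. Let $S'$ consist of $S$ and the finite places with $q_v\le\delta^{-D}$. Then $\rho_v(x,y)=1$ for $v\notin S'$.

For $v\in S'\setminus S$, let $\eta_v$ be the indicator function of $\{\|x\|_v=1\}$. For $v\in S'$, choose a continuous $\chi_v(x,y)\in[0,1]$, locally constant if $v$ is finite, which equals $1$ when $\|x\wedge y\|_v\ge\delta^D$ and vanishes near $x\wedge y=0$. Then $\eta_v(x)\eta_v(y)\rho_v(x,y)\chi_v(x,y)$ is a test function. We extend the sum to all of $\oo^{2(n+1)}$ and apply \eqref{equi}. The remaining pairs thus contribute at most
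$$\prod_{v\in S'}\iint\eta_v(x)\eta_v(y)\rho_v(x,y)\,dx\,dy+o(1)$$
to \eqref{pairs}. The factors with $v\in S$ are bounded by \eqref{loc}. If $v\notin S$ and $\|x\|_v=1$, the $y\in\oo_v^{n+1}$ with $\|x\wedge y\|_v\le q_v^{-j}$ have measure $q_v^{-nj}$. So the factor at $v$ is at most $1+\sum_{j\ge1}q_v^{(1-n)j}$, and the product of these is at most $1+C/M$. Letting $\delta\to0$ gives \eqref{M2}. \qed

\section{Proof of the main result}\label{S4}

The next proposition shows that, at any one place, finitely many approximate points suffice to reach all points.

\begin{proposition}\label{P2}
Let $v$ be any place, and let $f_0\in\cF(K_v)$ be smooth and admissible, with $V_{f_0}(K_v)\ne\emptyset$. There are a compact neighbourhood $\cN$ of $f_0$ consisting of smooth forms, and open sets $\cO_0,\dots,\cO_s\subset\PP^n(K_v)$, such that for every $f\in\cN$:
\begin{enumerate}
\item[(a)] $V_f(K_v)$ meets each $\cO_j$;
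\item[(b)] for each $Z\in V_f(K_v)$ there is $j\ge1$ with the following property. If $P\in\cO_0$ and $P'\in\cO_j$ lie on $V_f$, then $Z=P'\circ Q$ for some $Q\in Y_2(P)$ transversal to $P'$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T1}, assuming Proposition \ref{P2} and Theorem \ref{T2}]
Let $\varepsilon>0$, and take $M\ge M_0$ as in Lemma \ref{sieve}. Let $S$ consist of the archimedean places and the places of residue characteristic at most $M$. Apply \eqref{small} to $g=g_1\cdot\disc$, and put
$$\mathcal{K}_v=\{f\in\Omega_v:|g(f)|_v\ge\kappa\}.$$
After discarding at most $2\varepsilon A^{ND}$ forms, we may assume that $f$ has admissible reduction outside $S$ and that $f_{A,v}\in\mathcal{K}_v$ for all $v\in S$. In particular $f$ is smooth. We may also assume that $V_f$ is everywhere locally soluble.

The forms in $\mathcal{K}_v$ with a $K_v$-point make up a compact set of smooth admissible forms. We cover it by finitely many neighbourhoods from Proposition \ref{P2}, which we intersect with $\Omega_v$. This cover does not depend on $A$. It therefore suffices to treat the forms with $f_{A,v}\in\cN_v$ for one choice of neighbourhoods $\cN_v$, $v\in S$.

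Let $\cO_{v,0},\dots,\cO_{v,s_v}$ be the corresponding open sets. There are finitely many products $\prod_{v\in S}\cO_{v,j_v}$. By part (a) and Proposition \ref{P1}, after discarding $o(A^{ND})$ forms we may assume that $V_f(K)$ meets all of them.

Let $Z_v\in V_f(K_v)$ be given for $v\in S$, and let $j_v$ be the index from part (b). Choose $P,P'\in V_f(K)$ with $P\in\prod_v\cO_{v,0}$ and $P'\in\prod_v\cO_{v,j_v}$. With $P$ as base point, $\bu\mapsto P'\circ\Phi_2(\bu)$ is a polynomial map over $K$ to the cone over $V_f$. By part (b), for each $v\in S$ it has a nonzero value representing $Z_v$ at some $K_v$-point $\bu_v$. Weak approximation in affine space gives $\bu$ over $K$ close to every $\bu_v$. Its image is a rational point close to every $Z_v$.

Thus $\mathcal{C}_S=\prod_{v\in S}V_f(K_v)$, and $V_f$ satisfies weak approximation by Theorem \ref{T2}. Since $\varepsilon$ is arbitrary, the theorem follows.
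\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
Write $V_0=V_{f_0}$, fix $P_0\in V_0(K_v)$, and let $H=T_{P_0}$. By Lemma \ref{geom} and condition (iii), there is a smooth $K_v$-point $R_0$ of $V_0\cap H$ such that $L(R_0,P_0)\ne0$ and $\beta_{R_0}$ has rank at least two. By Lemmas \ref{geom}(b) and \ref{reg}, there is $Q_0\in V_0(K_v)$ such that $(R_0,Q_0)$ is regular for $H$.

Let $(f,P,Q)$ be close to $(f_0,P_0,Q_0)$, with $P,Q\in V_f(K_v)$. By regularity and the implicit function theorem, the equations
$$L(P,R)=f(R)=L(R,Q)=0$$
have a solution $R$ close to $R_0$. Then $L(R,P)$ and $L(Q,R)$ are nonzero, and two applications of (T) give $Q\in Y_2(P)$. Hence there are open neighbourhoods $\cN_0$ of $f_0$, $\cO_0$ of $P_0$ and $\mathcal{Q}$ of $Q_0$ such that
\begin{equation}\label{disc}
V_f(K_v)\cap\mathcal{Q}\subset Y_2(P)\qquad(f\in\cN_0,\ P\in V_f(K_v)\cap\cO_0).
\end{equation}

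Let $Z_0\in V_0(K_v)$. The nonempty open set $V_0(K_v)\cap\mathcal{Q}$ is Zariski dense in $V_0$, so it contains a point $Q_1$ transversal to $Z_0$. Put $P_0'=Q_1\circ Z_0$. By continuity, there are open neighbourhoods $\cN'$ of $f_0$, $\cO'$ of $P_0'$ and $\mathcal{W}$ of $Z_0$ with the following property. If $f\in\cN'$, and $P'\in\cO'$ and $Z\in\mathcal{W}$ lie on $V_f$, then $P'$ and $Z$ are transversal and $Q=P'\circ Z$ lies in $\mathcal{Q}$. In that case $Z=P'\circ Q$.

Finitely many of the sets $\mathcal{W}$ cover $V_0(K_v)$. Let $\cO_1,\dots,\cO_s$ be the corresponding sets $\cO'$. Since $\PP^n(K_v)$ is compact, the same sets $\mathcal{W}$ cover $V_f(K_v)$ for all $f$ near $f_0$. Together with \eqref{disc}, this gives (b) for small $\cN$. Each $\cO_j$ contains a smooth point of $V_0$, so (a) also holds for small $\cN$.
\end{proof}

\section{Properties of the secant and tangent process and the proof of Theorem \ref{T2}}\label{S5}

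In this section all implied constants depend only on $n$.

\begin{proposition}\label{P3}
There is $M_0=M_0(n)$ with the following property. Let $v$ be a finite place of residue characteristic greater than $M_0$. Let $f\in\cF(\oo_v)$ be smooth over $K_v$, with admissible reduction. Then $Y_5(P)=V_f(K_v)$ for every $P\in V_f(K_v)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T2}, assuming Proposition \ref{P3}]
Let $V=V_f$, let $P\in V(K)$, and let $T$ be a nonempty finite set of places disjoint from $S$. Let $Z_v\in V(K_v)$ for $v\in T$. It suffices to find rational points which are close to $P$ at the places in $S$ and close to $Z_v$ at each $v\in T$. With $P$ as base point, consider the polynomial map over $K$
$$\Psi(\bu,\bu')=\Phi_5(\bu')\circ(\Phi_5(\bu)\circ P).$$

Let $v\in T$. Since $V(K_v)$ is Zariski dense, it contains a point $U$ transversal to both $P$ and $Z_v$. By Proposition \ref{P3}, there are $\bu_v,\bu_v'$ over $K_v$ such that $\Phi_5(\bu_v)$ represents $U\circ P$ and $\Phi_5(\bu_v')$ represents $U\circ Z_v$. Then $\Psi(\bu_v,\bu_v')$ represents $Z_v$.

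This also shows that the polynomial $L(\Phi_5(\bu),P)L(P,\Phi_5(\bu))$ is not zero. So there is $\bu_0$ over $K$ with $\Phi_5(\bu_0)$ transversal to $P$. Then $\Psi(\bu_0,\bu_0)$ represents $P$.

Choose $(\bu,\bu')$ over $K$ close to $(\bu_0,\bu_0)$ at the places in $S$ and close to $(\bu_v,\bu_v')$ at each $v\in T$. Its image under $\Psi$ is the required point.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P3}]
Write $V=V_f$, $Y_j=Y_j(P)$ and $q=q_v$. We assume throughout that $M_0$, and hence $q$, is large in terms of $n$. Points are represented by vectors of norm $1$, and a bar denotes reduction. Call a smooth point of $\bar V(\FF_q)$ \emph{$j$-full} if every point of $V(K_v)$ reducing to it lies in $Y_j$.

\medskip
\textbf{Step 1: there are $\gtrsim q^{n-1}$ points which are $2$-full.}

Let $H=T_P$ be defined by a linear form $\ell$ of norm $1$. The quadratic form $L(\cdot,\bar P)$ is not identically zero on $\bar H$. If $\bar P$ is smooth, this is condition (ii), because $\bar H=T_{\bar P}$. If $\bar P$ is the node, it holds because the form has rank $n>2$, by Lemma \ref{geom}(c).

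The cubic $\bar V\cap\bar H$ is geometrically integral. By (iii) and Lang--Weil, it has $\gtrsim q^{n-2}$ smooth $\FF_q$-points $\bar R$ such that $L(\bar R,\bar P)\ne0$ and $\beta_{\bar R}$ has rank at least two. For each of them, Lemmas \ref{geom}(a) and \ref{reg} give $\gtrsim q^{n-2}$ points $\bar Q\in\bar V(\FF_q)$ such that $(\bar R,\bar Q)$ is regular for $\bar H$.

For fixed $\bar Q$, the corresponding points $\bar R$ lie in the set where three forms vanish with independent differentials. This set has dimension $n-3$, so there are $\lesssim q^{n-3}$ of them. Hence $\gtrsim q^{n-1}$ different points $\bar Q$ occur. They are smooth, since $L(\bar Q,\bar R)\ne0$.

Let $Q\in V(K_v)$ reduce to such a point. By Hensel's lemma, $\bar R$ lifts to a solution of $\ell(R)=f(R)=L(R,Q)=0$. Both $L(R,P)$ and $L(Q,R)$ are units. By (T), $R\in Y_1$ and $Q\in Y_2$.

\medskip
\textbf{Step 2: all but $O(q^2)$ smooth points are $3$-full.}

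Let $\mathcal{H}$ be the set of tangent hyperplanes at the $2$-full points, and let $m=\#\mathcal{H}$. By Step 1 and Lemma \ref{geom}(a), $m\gtrsim q^{n-1}$. We use the standard variance bound for incidences over a finite field (compare \cite{Vi}).

For $z\in\PP^n(\FF_q)$, let $\nu(z)$ be the number of hyperplanes in $\mathcal{H}$ containing $z$. Put $\pi_j=\#\PP^j(\FF_q)$. The mean of $\nu$ is $\lambda=m\pi_{n-1}/\pi_n\gtrsim q^{n-2}$. Since $\pi_{n-2}\pi_n\le\pi_{n-1}^2$,
$$\sum_z(\nu(z)-\lambda)^2=m\pi_{n-1}+m(m-1)\pi_{n-2}-\frac{m^2\pi_{n-1}^2}{\pi_n}\le m\pi_{n-1}.$$
So the number of $z$ with $\nu(z)<\lambda/2$ is at most $4m\pi_{n-1}/\lambda^2\lesssim q^2$.

Let $\bar Q\in\bar V(\FF_q)$ be smooth with $\nu(\bar Q)\ge\lambda/2$. There are $\gtrsim q^{n-2}$ points $\bar R$ which are $2$-full and satisfy $L(\bar R,\bar Q)=0$. By Lemma \ref{geom}(b), only $O(q^{n-3})$ of them also satisfy $L(\bar Q,\bar R)=0$. Choose one which does not.

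At $\bar R$, the differential of $\bar f$ is nonzero and vanishes on the vector $\bar Q$. The differential of $L(\cdot,\bar Q)$ takes the value $2L(\bar Q,\bar R)\ne0$ on this vector. So the two are independent. For any $Q\in V(K_v)$ reducing to $\bar Q$, Hensel's lemma lifts $\bar R$ to a solution of $f(R)=L(R,Q)=0$. Then $R\in Y_2$, and $Q\in Y_3$ by (T).

\medskip
\textbf{Step 3: all smooth points are $4$-full and $5$-full.}

Let $\bar Q\in\bar V(\FF_q)$ be smooth. There are $\gtrsim q^{n-1}$ points $\bar Q_1\in\bar V(\FF_q)$ transversal to $\bar Q$. They are smooth, and $\bar Q_1\mapsto\bar Q\circ\bar Q_1$ permutes them. Since $n-1>2$, Step 2 lets us choose $\bar Q_1$ so that both $\bar Q_1$ and $\bar Q\circ\bar Q_1$ are $3$-full.

Let $Q$ and $Q_1$ be any lifts to $V(K_v)$. They are transversal, and $Q_2=Q\circ Q_1$ reduces to $\bar Q\circ\bar Q_1$. Thus $Q_1,Q_2\in Y_3$, and $Q=Q_1\circ Q_2\in Y_4$ by (S). So all smooth points are $4$-full. The same argument now shows that they are $5$-full.

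\medskip
\textbf{Step 4: every point reducing to the node lies in $Y_5$.}

Let $Q\in V(K_v)$ reduce to the node. Choose coordinates over $\oo_v$ with $Q=(1,0,\dots,0)$, and write
$$f=x_0^2f_1(y)+x_0f_2(y)+f_3(y),\qquad y=(x_1,\dots,x_n).$$
Then $\bar f_1=0$, but $f_1\ne0$ because $V$ is smooth. Write $f_1=c\,\ell_1$ with $c\ne0$ and $\ell_1$ a linear form of norm $1$.

By Lemma \ref{geom}(c) and Lang--Weil, $W=\{\bar f_2=\bar f_3=0\}$ has an $\FF_q$-point $\bar y$ with $\bar\ell_1(\bar y)\ne0$. The system
$$f_1(y)+f_2(y)=0,\qquad f_3(y)=0$$
reduces to the equations of $W$, which is smooth. Hence a vector representing $\bar y$ lifts to a solution $y\in\oo_v^n$. For this solution, $f_1(y)\ne0$ and
$$f(s,ty)=f_1(y)\,st(s-t).$$
Therefore $Q_1=(0,y)$ and $Q_2=(1,y)$ are transversal points of $V$ with $Q_1\circ Q_2=Q$. As $\bar y\ne0$, neither reduces to the node. They lie in $Y_4$ by Step 3, and so $Q\in Y_5$ by (S).
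\end{proof}

\section{Appendix A: Proof of Lemma \ref{sieve}}

We first show that, over an algebraically closed field of characteristic zero, the inadmissible forms lie in a set of dimension at most $N-2$.

If (i) fails, there are either two singular points or one singular point whose quadratic part has rank less than $n$. Singularity at two given points imposes $2(n+1)$ independent linear conditions, as one sees by taking coordinate points, and the points vary in $2n$ dimensions. A degenerate singularity at a given point imposes $n+2$ conditions, and the point varies in $n$ dimensions. Both cases give dimension at most $N-2$.

The pairs $(f,R)$ with $R$ a smooth point of $V_f$ form a variety of dimension $N+n-1$. Fix $R=(1,0,\dots,0)$ and $T_R=\{x_n=0\}$. Then
$$f=ax_0^2x_n+x_0f_2(x_1,\dots,x_n)+f_3(x_1,\dots,x_n),$$
and $\beta_R=f_2(x_1,\d�ots,x_{n-1},0)$ is an arbitrary quadratic form in $n-1$ variables.

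The condition $\beta_R=0$ has codimension $\binom n2$. So the forms failing (ii) have dimension at most $N+n-1-\binom n2\le N-3$. The condition that $\beta_R$ has rank one has codimension $\binom{n-1}2\ge3$, so these pairs have dimension at most $N+n-4$. Over a form failing (iii), the fibre has dimension at least $n-2$. Hence those forms have dimension at most $N-2$.

It follows that there are nonzero integer polynomials $g_1,g_2$, coprime over $\QQ$, which vanish at all inadmissible forms in characteristic zero. By Chevalley's theorem and the constructibility of fibre dimension, the inadmissible forms make up a constructible subset of $\mathbb{A}^N$ over $\ZZ[1/6]$. So $g_1$ and $g_2$ also vanish at all inadmissible forms in every sufficiently large characteristic.

Regard $G_i(f)=\Nm_{K/\QQ}g_i(f)$ as a polynomial in $ND$ integer variables. After a linear change of variables over $\mathbb{C}$, it is a product of $D$ copies of $g_i$ in disjoint sets of variables. Hence $G_1$ and $G_2$ are coprime. If $f$ has inadmissible reduction at a place above a large prime $p$, then $p$ divides both $G_1(f)$ and $G_2(f)$.

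Ekedahl's sieve \cite{Ek}, in the form of \cite[Lemma 5.1]{Po}, states the following. For coprime integer polynomials $G_1,G_2$, the upper density of the integer vectors at which they have a common prime factor greater than $M$ tends to $0$ as $M\to\infty$. This proves the lemma. \qed

\end{document}
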